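\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CONGEST}{\ensuremath{\mathsf{CONGEST}}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\dv}{div}

\title{Near-Optimal Distributed Maximum Flow\\ with Many Sources and Sinks in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the maximum flow problem with arbitrarily many sources and sinks in a directed planar network in the \CONGEST{} model. For polynomially bounded integer capacities, we give a deterministic algorithm that finds an exact maximum flow and a minimum cut in $O(D\log^6 n)$ rounds, where $D$ is the hop diameter. This is optimal up to polylogarithmic factors. Even for one source and one sink, the best previous bound was $\min\{\tO(D^2),D\cdot n^{o(1)}\}$, with randomization. We also obtain maximum matchings and minimum-weight vertex covers of bipartite planar networks in $O(D\log^6 n)$ rounds. Like the distributed routing schemes of Dou et al., our algorithm makes a separator recursion cheap by approximation. It uses a sketch of near-linear size for the cuts across the boundary of a planar piece. The sketch is integral, exactly submodular, and can be composed recursively.
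\end{abstract}

\section{Introduction}

Many tasks in a network amount to moving a commodity from the nodes that have it to the nodes that need it without overloading a link. The \emph{maximum flow problem with multiple sources and sinks} asks how much can be moved, and how. Its special cases include maximum $st$-flow and maximum bipartite matching. In a distributed system, the nodes have to solve it by exchanging short messages, and each of them initially sees only its own links.

For general networks with $n$ nodes and hop diameter $D$, the problem needs $\widetilde\Omega(\sqrt n+D)$ rounds in the \CONGEST{} model~\cite{DasSarma}. Planar networks escape this bound. Ghaffari and Haeupler~\cite{GHa,GHb} computed embeddings and minimum spanning trees in $\tO(D)$ rounds, which has since been the target for other global problems.

For distances, this target has largely been reached. Li and Parter~\cite{LP19} split the network recursively along separators with $\tO(D)$ nodes. They compute all distances between these nodes, which takes $\tO(D^2)$ rounds. Dou, G\"otte, Hillebrandt, Scheideler, and Werthmann~\cite{Dou} avoided the quadratic cost for routing schemes of stretch $1+\epsilon$. They treat each distance scale $\Delta$ on its own, confine it to a part of diameter $\tO(\Delta)$, and keep only $\tO(\epsilon^{-1})$ \emph{portals}, spaced $\epsilon\Delta$ apart, on each separator path. For directed graphs, Parter~\cite{Parter} solved reachability in $\tO(D)$ rounds, and Le, Tierno, and Yang~\cite{LTY} approximated single-source shortest paths in $\tO(D/\epsilon)$ rounds. With their labels as a black box, Senge~\cite{Senge} obtained exact distances for nonnegative weights in $\tO(D)$ rounds.

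Flows have lagged behind. De Vos~\cite{deVos} gave a bound of $D\cdot n^{1/2+o(1)}$, which also covers minimum-cost flow. Abd-Elhaleem, Dory, Parter, and Weimann~\cite{ADPW} found a maximum $st$-flow in $\tO(D^2)$ rounds through shortest paths with negative lengths in the dual graph. Senge~\cite{Senge} improved this to $\min\{\tO(D^2),D\cdot n^{o(1)}\}$. Both algorithms are randomized. Senge reaches $\tO(D)$ if $s$ and $t$ share a face, and for the minimum $st$-cut of an undirected network.

These duality-based algorithms do not extend to many sources and sinks, as adding a super source and a super sink destroys planarity. Miller and Naor~\cite{MN} reduce the problem to dual shortest paths if the amount sent or received by every terminal is known, but finding these amounts is the hard part. Even sequentially, near-linear time took new ideas~\cite{BKMNW}. We know of no earlier $\tO(\mathrm{poly}(D))$ bound for the general problem in \CONGEST. For bipartite matching, Izumi, Kitamura, Naruse, and Schwartzman~\cite{IKNS} need $\tO(\tau^4D+\tau^7)$ rounds at treewidth $\tau$, which gives $\tO(D^7)$ for planar networks. They search for one augmenting path per separator node, so even an $\tO(D)$-round search would leave their scheme at $\tO(D^2)$. This raises the following question: \emph{Can an exact maximum flow in a directed planar network be computed in $\tO(D)$ rounds, for any number of sources and sinks?}

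We show that it can, and deterministically. Our starting point is the idea of Dou et al.\ to make the separator recursion cheap by approximation. Our sketch resembles their scheme in keeping few portals per scale. Portals themselves go back to sequential distance approximation~\cite{KS,Thorup}. Our portals are squares in a table of cut values. Submodularity limits a certain mass between two entries of value below $\Delta$ to $2\Delta$, and this plays the role of the diameter bound. A portal uses up $\Omega(\epsilon\Delta)$ of this mass, so each diagonal of the table has $O(\epsilon^{-1})$ portals per scale and resolution.

Two further ideas come from earlier work. Le et al.~\cite{LTY} observed that a recursion can be continued if an approximate summary is turned back into an object with the planar structure. They construct a planar graph by linear programming, whereas our sketch keeps the required structure by itself and stays integral. From Borradaile et al.~\cite{BKMNW}, we take the plan of tolerating imbalances on the separators and removing them only at the very end.

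\subsection{Model and Problem}

\textbf{The \CONGEST{} model.} The network is a connected simple planar graph $G=(V,E)$ with $n\ge2$ nodes that have unique identifiers. In each synchronous round, one \emph{word} of $O(\log n)$ bits can be sent over each edge in each direction. The nodes know $n$ and a bound $W=n^{O(1)}$ with $W\geq 1$.

\medskip\noindent\textbf{Flows and cuts.} Each edge $\{v,w\}$ has capacities $u(v,w),u(w,v)\in\{0,\dots,W\}$, known to its endpoints. Each node has an integer \emph{supply} $b(v)$ with $|b(v)|\le W$. Sources have positive supply and sinks have negative supply. For a vector $x$, we write $x^+=\max\{x,0\}$, $x^-=\max\{-x,0\}$, and $x(X)=\sum_{v\in X}x(v)$.

A \emph{pseudoflow} assigns integers $f(v,w)=-f(w,v)\le u(v,w)$ to the edges. Its divergence is $\dv f(v)=\sum_w f(v,w)$. It is a \emph{flow} if $-b^-\le\dv f\le b^+$, and then its value is $(\dv f)^+(V)$. The value of a cut $X\subseteq V$ is $u(X,V\setminus X)+b^+(V\setminus X)+b^-(X)$. We denote the minimum cut value by $\OPT$. No flow has value larger than $\OPT$. In the end, each node must know the flow on its edges and its side of the cut.

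\section{Our Contribution \& Organization}

Our main result is the following.

\begin{theorem}\label{thm:main}
There is a deterministic \CONGEST{} algorithm that computes an integral maximum flow and a minimum cut of a directed planar network, with any number of sources and sinks, in $O(D\log^6n)$ rounds. Once an embedding is known, all local computations take polynomial time.
\end{theorem}

On a path, the flow on the first edge depends on the capacity of the last one, so $\Omega(D)$ rounds are necessary.

\begin{corollary}\label{cor:main}
The following can be computed exactly and deterministically in $O(D\log^6n)$ rounds:
\begin{enumerate}
\item a maximum flow and a minimum cut between two nodes, or two disjoint node sets, of a directed planar network;
\item a maximum-cardinality matching of a bipartite planar network;
\item a minimum-weight vertex cover and a maximum-weight independent set of a bipartite planar network with node weights in $\{0,\dots,W\}$.
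\end{enumerate}
\end{corollary}

The algorithm has two phases. The first repeatedly computes a pseudoflow that halves the minimum cut value of the residual network. The second turns the sum of these pseudoflows into a flow.

Section~\ref{sec:tools} collects facts on submodular functions and describes a recursive decomposition into pieces with $O(D)$ terminals each. Section~\ref{sec:sketch} presents our main primitive, the portal sketch. It describes a piece without inner sources and sinks in $\tO(D)$ words. In Section~\ref{sec:approx}, we show that inner sources and sinks can be moved to the terminals without changing any relevant cut value. Together with the sketch, this gives the halving step. Section~\ref{sec:exact} completes both phases. The construction of the decomposition and the analysis of the sketch are in Appendices~\ref{app:layout} and~\ref{app:sketch}.

\section{Tools \& Techniques}\label{sec:tools}

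\textbf{Cut functions.} We describe parts of the network only by their cut values. A \emph{cut function} on a finite set $U$ is a submodular function $c:2^U\to\mathbb Z_{\ge0}$ with $c(\emptyset)=c(U)=0$. Its \emph{base polyhedron} is
\[
B(c)=\{d\in\mathbb R^U: d(U)=0,\ d(X)\le c(X)\text{ for all }X\subseteq U\}.
\]
For a single edge $\{p,q\}$ with its two capacities, $B(c)$ is the segment of vectors $\lambda(e_p-e_q)$ with $-u(q,p)\le\lambda\le u(p,q)$. Here, $e_p$ is the unit vector of $p$. A cut function on $S\subseteq U$ is extended to $U$ by $X\mapsto c(X\cap S)$, and vectors are extended by zeros.

Two sets $I,J\subseteq U$ \emph{cross} if $I\cap J$, $I\setminus J$, $J\setminus I$, and $U\setminus(I\cup J)$ are all nonempty. We use the following standard facts as black boxes. The running times assume that the functions can be evaluated.

\begin{lemma}[Base Polyhedra, see \cite{Fujishige,Groenevelt,Schrijver}]\label{lem:base}
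Let $c,c_1,\dots,c_m$ be cut functions on $U$.
\begin{enumerate}
\item[(a)] We have $c(X)=\max\{d(X):d\in B(c)\}$ for all $X$.
\item[(b)] We have $B(\sum_ic_i)=\sum_iB(c_i)$. An integer point of the left side is a sum of integer points of the $B(c_i)$, and these can be found in polynomial time.
\item[(c)] For $T\subseteq U$, the function $H(Y)=\min\{c(X):X\cap T=Y\}$ is a cut function on $T$, and $B(H)$ consists of the vectors of $B(c)$ that vanish outside $T$.
\item[(d)] Submodular functions can be minimized in polynomial time. So can separable convex functions over the integer points of $B(c)$.
\item[(e)] Let $\mathcal F$ be a family of nonempty proper subsets of $U$ that contains all singletons, and let $g:\mathcal F\to\mathbb Z_{\ge0}$. Suppose that all crossing $I,J\in\mathcal F$ satisfy $I\cap J,I\cup J\in\mathcal F$ and $g(I)+g(J)\ge g(I\cap J)+g(I\cup J)$. Then $\{d:d(U)=0,\ d(I)\le g(I)\text{ for all }I\in\mathcal F\}$ is the base polyhedron of a cut function.
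\end{enumerate}
\end{lemma}

For a supply vector $b\in\mathbb Z^U$ and an integer point $d\in B(c)$, define
\begin{align*}
\cut_{c,b}(X)&=c(X)+b^+(U\setminus X)+b^-(X)=c(X)-b(X)+b^+(U),\\
\gain_b(d)&=b^+(U)-(b-d)^+(U).
\end{align*}
The \emph{residual instance} consists of the cut function $c-d$ and the supplies $b-d$. Directly from the definitions and $d(U)=0$, we get
\begin{equation}\label{eq:residual}
\cut_{c,b}(X)=\gain_b(d)+\cut_{c-d,\,b-d}(X),
\qquad \|b-d\|_1=\|b\|_1-2\gain_b(d).
\end{equation}
The gain of a pseudoflow $f$ is $\gain_b(\dv f)$. Its residual instance is the network with capacities $u-f$ and supplies $b-\dv f$.

\medskip\noindent\textbf{Layout and pieces.} Like \cite{LP19,Dou}, we recurse along separators taken from a spanning tree. It is convenient to first lay the graph out on a line, following an Euler tour of a BFS tree. We call the nodes of the new graph \emph{positions}. Two edges $\{p,q\}$ and $\{p',q'\}$ between positions \emph{cross} if $p<p'<q<q'$, up to renaming.

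\begin{lemma}[Layout]\label{lem:layout}
In $O(D\log n)$ rounds, one can deterministically compute an instance $G'$ on positions $[N]=\{1,\dots,N\}$, $N\le6n$, each hosted by a node of $G$, with the following properties.
\begin{enumerate}
\item \textbf{Equivalence:} Capacities and supplies are polynomially bounded, and $\OPT$ is unchanged. Flows and minimum cuts of $G'$ translate locally into flows and cuts of $G$ of the same value.
\item \textbf{Two pages:} Each edge is \emph{upper} or \emph{lower}, and no two edges of the same kind cross. Each position has at most one upper edge and between one and three lower edges.
\item \textbf{Pieces:} For each level $0,\dots,L=\lceil\log_2N\rceil$, the positions are partitioned into \emph{pieces}. A piece consists of one interval, or of two intervals that are joined by an upper edge. No upper edge leaves a piece. Level $0$ is the single interval $[N]$, and at level $L$ all intervals are singletons. Each piece of level $\ell<L$ is the union of $O(1)$ \emph{children} of level $\ell+1$, and each interval of a child lies in an interval of the parent.
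\item \textbf{Terminals:} A lower edge is \emph{internal} to a piece $P$ if one interval of $P$ contains both endpoints. The set $T_P$ of positions in $P$ that have a non-internal lower edge has size $O(D)$.
\item \textbf{Communication:} Each piece has a \emph{leader} among its hosts. All pieces of one level can simultaneously gather $x$ words at their leaders, or broadcast $x$ words to their hosts, in $O(D+x)$ rounds.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:layout}. The root has no terminals, and every position of a leaf is a terminal. For an inner piece $P$, let $U_P$ be the union of the sets $T_Q$ of its children $Q$. Let $E_P$ be the set of lower edges that are internal to $P$ but to no child. Then $T_P\subseteq U_P$, all endpoints of $E_P$ lie in $U_P$, and $|U_P|+|E_P|=O(D)$. Every lower edge belongs to exactly one set $E_P$. From now on, planarity enters only through the next lemma.

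\begin{lemma}[Assembly]\label{lem:assembly}
Let $P$ be an inner piece.
\begin{enumerate}
\item The sets $T_Q$ form a noncrossing partition of $U_P$. That is, there are no $p<q<p'<q'$ with $p,p'\in T_Q$ and $q,q'\in T_{Q'}$ for $Q\ne Q'$.
\item Starting from $U_P$, one can add the edges of $E_P$ and delete the positions of $U_P\setminus T_P$ in the following way. When an edge is added, its endpoints are consecutive among the remaining positions. When a position is deleted, all its edges in $E_P$ have been added.
\end{enumerate}
\end{lemma}
\begin{proof}
Four such positions would force the two intervals of $Q$ to alternate with the two intervals of $Q'$. The upper edges joining them would cross.

For the second part, add the edges $\{p,q\}$, $p<q$, by increasing length $q-p$. Before adding $\{p,q\}$, delete all remaining positions $t$ with $p<t<q$. A lower edge at such a $t$ does not cross $\{p,q\}$, so it lies within $[p,q]$. It is thus internal to $P$ and shorter than $\{p,q\}$. Hence $t\notin T_P$, and all edges of $t$ in $E_P$ have been added. Finally, delete the remaining positions outside $T_P$.
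\end{proof}

\section{Portal Sketches for Circular Cut Functions}\label{sec:sketch}

We now introduce the class of functions that our leaders exchange. If the terminals of a plane graph lie on one face, its terminal cuts are governed by dual distances between the gaps separating consecutive terminals (see, e.g., \cite{KR}). The following definition captures this without reference to a graph.

\begin{definition}[Circular Cut Function]
Let $T=\{t_1<\dots<t_k\}$. A polyhedron in $\mathbb R^T$ is \emph{circular} if it is defined by $d(T)=0$ and by lower and upper bounds on sums $d(I)$, where $I$ is an interval of $T$. A cut function $H$ is circular if $B(H)$ is.
\end{definition}

An \emph{arc} is a nonempty proper subset of $T$ that is an interval or the complement of one. By Lemma~\ref{lem:base}(a), a circular $H$ satisfies
\begin{equation}\label{eq:arcs}
B(H)=\{d:d(T)=0,\ d(I)\le H(I)\text{ for all arcs }I\}.
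\end{equation}
So $H$ is determined by $O(k^2)$ numbers. For $k=\Theta(D)$, sending them all would take $\Theta(D^2)$ rounds. Rounding them independently does not help us either, because it destroys the submodularity that the next level relies on. The following theorem solves both problems.

\begin{theorem}[Portal Sketch]\label{thm:sketch}
Let $H$ be a circular cut function on $k\le n^{O(1)}$ elements with values at most $n^{O(1)}$, and let $0<\epsilon<1$. In polynomial time, one can compute a sketch of $O(\epsilon^{-1}k\log^3n)$ words that determines a circular cut function $\tH$ with
\[
(1-\epsilon)H(Y)\le\tH(Y)\le H(Y)\qquad\text{for all }Y\subseteq T.
\]
Given the sketch, $\tH$ can be evaluated in polynomial time.
\end{theorem}

We describe the construction here and analyze it in Appendix~\ref{app:sketch}. The case $k\le1$ is trivial. Otherwise, append dummy elements, on which $H$ does not depend, until $k$ is a power of two. For $0\le i,j\le k$, set $A(i,j)=H(S(i,j))$, where
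\[
S(i,j)=\begin{cases}\{t_{i+1},\dots,t_j\}&\text{if }i\le j,\\ T\setminus\{t_{j+1},\dots,t_i\}&\text{if }i>j.\end{cases}
\]
For $1\le p,q\le k$ with $p\ne q$, the \emph{cell} $(p,q)$ has the \emph{mass}
\[
\mu(p,q)=A(p-1,q-1)+A(p,q)-A(p-1,q)-A(p,q-1).
\]
Let $K$ be the set of elements met strictly between $t_p$ and $t_q$ when walking forward cyclically from $t_p$. By submodularity,
\begin{equation}\label{eq:mass}
\mu(p,q)=H(K\cup\{t_p\})+H(K\cup\{t_q\})-H(K)-H(K\cup\{t_p,t_q\})\ge0.
\end{equation}
A rectangle $R=[i_0,i_1]\times[j_0,j_1]$ of grid points contains the cells $(p,q)$ with $i_0<p\le i_1$ and $j_0<q\le j_1$. It is \emph{clean} if $p\ne q$ for all of them. In that case, its total mass telescopes:
\begin{equation}\label{eq:rect}
\mu(R)=A(i_0,j_0)+A(i_1,j_1)-A(i_0,j_1)-A(i_1,j_0)\le A(i_0,j_0)+A(i_1,j_1).
\end{equation}

In the first stage, we choose the portals. A clean square $R$ is a \emph{portal} if $\mu(R)>\epsilon\cdot\min_{(i,j)\in R}A(i,j)$. Starting from $[0,k]^2$, we split a square of side at least $2$ into its four quarters whenever it is a portal or is not clean. The squares that remain unsplit are \emph{final}.

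In the second stage, we write the sketch. It lists the final squares and the values of $A$ on their boundaries.

In the third stage, the receiver fills in the table. On all boundaries, it sets $\tA=A$. At a point $(i,j)$ of a clean final square $[i_0,i_1]\times[j_0,j_1]$, it sets
\begin{equation}\label{eq:fill}
\tA(i,j)=\max\bigl\{A(i_0,j)+A(i,j_0)-A(i_0,j_0),\ A(i,j_1)+A(i_1,j)-A(i_1,j_1)\bigr\}.
\end{equation}
This is the classical Fr\'echet lower bound for a mass distribution with given row and column sums. The function $\tH$ is defined by the polyhedron \eqref{eq:arcs} with $\tA$ in place of $A$.

\section{An Efficient Algorithm for Halving the Minimum Cut}\label{sec:approx}

Our next goal is a pseudoflow that achieves a constant fraction of the optimal gain.

\begin{lemma}[Halving]\label{lem:halving}
For any polynomially bounded capacities and supplies on $G'$, a pseudoflow of gain at least $\OPT/2$ can be computed in $O(D\log^5n)$ rounds. If $\OPT=0$, a cut of value $0$ can be computed within the same bound.
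\end{lemma}

Each piece $P$ reports two things to its parent: a circular cut function $\tH_P$ on $T_P$ and a supply vector $b_P$ on $T_P$. In effect, it pretends that all its sources and sinks sit on its terminals. A leaf reports its own supplies and the cut function of its upper edge, or the zero function if it has none. Cut functions on at most two elements are always circular.

Set $\epsilon=1/(2L)$. We process the levels from the bottom up. The leader of an inner piece $P$ performs four steps.
\begin{enumerate}
\item \textbf{Collect the Children:} Gather the reports of the children $Q$ and the edges $E_P$. Let $\kappa_P$ be the cut function of $E_P$. On $U_P$, define $c_P=\kappa_P+\sum_Q\tH_Q$ and $\beta_P=\sum_Qb_Q$.
\item \textbf{Route Locally:} Find an integer point $d_P\in B(c_P)$ for which $r_P=\beta_P-d_P$ minimizes
\begin{equation}\label{eq:objective}
2\sum_{p\in U_P\setminus T_P}|r_P(p)|+\sum_{p\in T_P}|r_P(p)|.
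\end{equation}
\item \textbf{Restrict to the Terminals:} Let $b_P$ be the restriction of $r_P$ to $T_P$. Set $m_P=\gain_{\beta_P}(d_P)$ and $H_P(Y)=\min\{c_P(X)-d_P(X):X\cap T_P=Y\}$.
\item \textbf{Place Portals:} Obtain $\tH_P$ from $H_P$ by Theorem~\ref{thm:sketch}. Report its sketch and $b_P$.
\end{enumerate}
Then we process the levels from the top down. Each piece receives an integer point $y_P\in B(\tH_P)$, which is the empty vector at the root.
\begin{enumerate}
\setcounter{enumi}{4}
\item \textbf{Distribute the Flow:} As $B(\tH_P)\subseteq B(H_P)$, Lemma~\ref{lem:base}(c) gives $d_P+y_P\in B(c_P)$. Use Lemma~\ref{lem:base}(b) to write
\begin{equation}\label{eq:split}
d_P+y_P=\dv g_P+\sum_Qy_Q,
\end{equation}
with a pseudoflow $g_P$ on $E_P$ and integer points $y_Q\in B(\tH_Q)$. Broadcast $g_P$ and the $y_Q$. At a leaf, $y_P$ is the divergence of a pseudoflow on its upper edge.
\end{enumerate}
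This assigns a value to every edge exactly once, and the result is a pseudoflow $f$. We first check that Step~4 is legitimate.

\begin{lemma}\label{lem:circular}
If all $\tH_Q$ are circular, then $H_P$ is circular.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:base}(c), $B(H_P)$ consists of the vectors of $B(c_P)-d_P$ that vanish outside $T_P$. By Lemma~\ref{lem:base}(b), $B(c_P)-d_P$ is a sum of translates of the $B(\tH_Q)$ and of one segment per edge of $E_P$, all translated by vectors of sum zero. Such translations preserve circularity. We build $B(H_P)$ in the order of Lemma~\ref{lem:assembly}. This is allowed because forcing a coordinate to zero commutes with adding a segment that does not involve it. Three operations occur.

\emph{Combining the children.} We claim that a product of circular polyhedra on the blocks of a noncrossing partition of $U$ is circular. Some block $S$ is an interval of $U$, and by induction the product on $U\setminus S$ is circular. The equation $d(S)=0$ and the constraints within $S$ concern intervals of $U$. If $I$ is an interval of $U\setminus S$, then $I$ or $I\cup S$ is an interval of $U$, and $d(I)=d(I\cup S)$. This proves the claim.

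\emph{Adding an edge.} Let $\pi_0,\pi_1,\dots$ be the prefix sums of $d$ over the remaining positions. Bounds on interval sums are exactly the difference constraints $\pi_j-\pi_i\le\gamma$. The endpoints of the edge are consecutive, so adding its segment changes only one prefix sum $\pi_i$, by an amount from a fixed range. The new polyhedron is therefore described by difference constraints with one extra variable, the old value of $\pi_i$. Fourier--Motzkin elimination of this variable again yields difference constraints.

\emph{Deleting a position.} We set $d(t)=0$ and drop $t$. Intervals remain intervals.
\end{proof}

Next, we show that Steps~2 and~3 lose nothing. It is essential that all terms on the right side of the following identity are nonnegative. This is why a relative error in $H_P$ causes only a relative error in the cut values.

\begin{lemma}[Moving the Supplies]\label{lem:move}
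We have $m_P\ge0$, and every $Y\subseteq T_P$ satisfies
\[
\min_{X\cap T_P=Y}\cut_{c_P,\beta_P}(X)=m_P+\cut_{H_P,b_P}(Y).
\]
\end{lemma}
\begin{proof}
We drop the index $P$, except in $b_P$, and write $c'=c-d$. Call $X\subseteq U$ \emph{tight} if $c'(X)=0$. As $c'$ is nonnegative and submodular, tight sets are closed under union and intersection. Let $Z_p$ be the smallest tight set containing $p$. If $q\in Z_p\setminus\{p\}$, then every set that contains $p$ but not $q$ has $c'\ge1$. Hence $d+e_p-e_q\in B(c)$. This exchange lowers $r(p)$ by one and raises $r(q)$ by one. It would decrease \eqref{eq:objective} in each of the following cases, so none of them occurs for $q\in Z_p$:
\[
\text{(i) }r(p)>0>r(q);\qquad
\text{(ii) }p\notin T,\ r(p)>0,\ q\in T;\qquad
\text{(iii) }p\in T,\ q\notin T,\ r(q)<0.
\]
Let $X_0$ be the union of all $Z_p$ with $r(p)>0$. It is tight, and by (i) it has $\cut_{c',r}(X_0)=0$. So \eqref{eq:residual} gives $m=\cut_{c,\beta}(X_0)\ge0$.

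By \eqref{eq:residual}, it remains to show that $\min_{X\cap T=Y}\cut_{c',r}(X)=\cut_{H,b_P}(Y)$. The inequality ``$\ge$'' follows by dropping the supplies outside $T$. For the converse, define the tight sets
\[
Z'=\bigcup_{p\notin T,\ r(p)>0}Z_p\qquad\text{and}\qquad Z''=Z'\cup\bigcup_{p\in T}Z_p.
\]
By (ii), $Z'$ avoids $T$. By (i) and (iii), $Z''$ contains no $q\notin T$ with $r(q)<0$. Choose $X$ with $X\cap T=Y$ and $c'(X)=H(Y)$, and let $X'=(X\cup Z')\cap Z''$. Then $X'\cap T=Y$. By submodularity, taking the union or intersection with a tight set does not increase $c'$, so $c'(X')\le H(Y)$. Outside $T$, the set $X'$ contains all elements with $r>0$ and none with $r<0$. These elements contribute nothing to the cut value, and thus $\cut_{c',r}(X')\le\cut_{H,b_P}(Y)$.
\end{proof}

We can now compare the reports with the real network. Consider the instance formed by the positions of $P$, their supplies and upper edges, and the lower edges internal to $P$. Let $\Gamma_P(Y)$ be its minimum cut value among the sets $X\subseteq P$ with $X\cap T_P=Y$. Let $M_P$ be the sum of $m_R$ over all inner pieces $R$ in the subtree of $P$, including $P$. Define $\tG_P(Y)=M_P+\cut_{\tH_P,b_P}(Y)$.

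\begin{lemma}\label{lem:error}
A piece $P$ of level $\ell$ satisfies $(1-\epsilon)^{L-\ell}\,\Gamma_P\le\tG_P\le\Gamma_P$.
\end{lemma}
\begin{proof}
For leaves, the two functions coincide. In an inner piece, the children interact only through $E_P$, so
\begin{equation}\label{eq:gamma}
\Gamma_P(Y)=\min_{X\subseteq U_P,\ X\cap T_P=Y}\Bigl(\kappa_P(X)+\sum_Q\Gamma_Q(X\cap T_Q)\Bigr).
\end{equation}
Replace each $\Gamma_Q$ by $\tG_Q$. By induction, this multiplies the right side by a factor in $[(1-\epsilon)^{L-\ell-1},1]$. The expression in parentheses becomes $\sum_QM_Q+\cut_{c_P,\beta_P}(X)$. By Lemma~\ref{lem:move}, its minimum is $M_P+\cut_{H_P,b_P}(Y)$. All terms are nonnegative, so passing from $H_P$ to $\tH_P$ costs a further factor in $[1-\epsilon,1]$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:halving}]
At the root, $\Gamma(\emptyset)=\OPT$ and $\tG(\emptyset)=M_{\mathrm{root}}$. Thus $M_{\mathrm{root}}\ge(1-\epsilon)^L\,\OPT\ge\OPT/2$.

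\emph{The gain.} Let $f_P$ be the restriction of $f$ to the upper and internal lower edges of $P$. Let $\rho_R=r_R-b_R$ be the part of $r_R$ outside $T_R$. We claim that
\[
b|_P-\dv f_P=b_P-y_P+\sum_{R}\rho_R,
\]
where $R$ ranges over the inner pieces in the subtree of $P$. This holds for leaves. For an inner piece, add up the claims for the children and subtract $\dv g_P$. By \eqref{eq:split}, the terms other than the $\rho_R$ sum to $\beta_P-d_P-y_P=b_P+\rho_P-y_P$, which proves the claim. At the root, we obtain
\[
(b-\dv f)^+([N])\le\sum_R\rho_R^+(U_R)=\sum_R\bigl(\beta_R^+(U_R)-b_R^+(T_R)-m_R\bigr)=b^+([N])-M_{\mathrm{root}}.
\]
The last sum telescopes because $\beta_R^+(U_R)=\sum_Qb_Q^+(T_Q)$. Hence the gain is at least $M_{\mathrm{root}}$.

\emph{The cut.} If $\OPT=0$, we replace Step~5. The leader of $P$ receives a set $Y$ with $\Gamma_P(Y)=0$, starting with $\emptyset$ at the root. By \eqref{eq:gamma} and Lemma~\ref{lem:error}, some $X$ with $X\cap T_P=Y$ has $\cut_{c_P,\beta_P}(X)=0$, and all $M_Q$ vanish. The leader finds such an $X$. Then $\kappa_P(X)=0$ and $\tG_Q(X\cap T_Q)=0$, so $\Gamma_Q(X\cap T_Q)=0$ by Lemma~\ref{lem:error}. It passes $X\cap T_Q$ to each child $Q$. The sets received by the leaves form a cut of value $0$.

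\emph{The complexity.} As $m_P\ge0$, \eqref{eq:residual} gives $\|b_P\|_1\le\|r_P\|_1\le\|\beta_P\|_1$. By induction, $\|\beta_P\|_1\le\|b|_P\|_1$, and so $\|d_P\|_1\le2\|b\|_1$. Therefore, $\max H_P$ exceeds $\sum_Q\max\tH_Q$ by at most $2\|b\|_1$ plus the total capacity of $E_P$. There are $O(NL)$ pieces, so all numbers are polynomially bounded. A report has $O(\epsilon^{-1}D\log^3n)=O(D\log^4n)$ words, and all other messages of a piece have $O(D)$ words in total. By Lemma~\ref{lem:layout}, the $L+1$ levels take $O(D\log^5n)$ rounds. The local computations are polynomial by Lemma~\ref{lem:base} and Theorem~\ref{thm:sketch}.
\end{proof}

\section{Computing an Exact Maximum Flow}\label{sec:exact}

We finish in three stages. The first iterates Lemma~\ref{lem:halving} until the gain is optimal. The second removes the part of the pseudoflow that starts or ends in the wrong place. The third translates the result back to $G$.

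\subsection{Stage 1: Find an Optimal Pseudoflow}

Start with $f=0$. Apply Lemma~\ref{lem:halving} to the residual instance of $f$, add the result to $f$, and repeat. Gains add up, and by \eqref{eq:residual}, the minimum cut value of the residual instance at least halves in each iteration. It is an integer that is initially at most $nW$, so it is zero after $\lfloor\log_2(nW)\rfloor+1$ iterations. Now $f$ has gain $\OPT$. One more application of the lemma finds a residual cut of value $0$, which is a minimum cut of $G'$ by \eqref{eq:residual}.

All instances are polynomially bounded: residual capacities never exceed $u(p,q)+u(q,p)$, and the $\ell_1$-norm of the supplies never grows. This stage takes $O(D\log^6n)$ rounds.

\subsection{Stage 2: Turn the Pseudoflow into a Flow}

Sequentially, one would decompose $f$ into paths and discard those with a wrong endpoint. These paths can be much longer than $D$, so we trace them through the hierarchy, many at a time.

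\begin{lemma}[Trimming]\label{lem:trim}
Given a pseudoflow $f$ on $G'$, a flow whose value is at least the gain of $f$ can be computed in $O(D\log n)$ rounds.
\end{lemma}
\begin{proof}
Let $d=\dv f$. Give each position $p$ exactly $d^+(p)$ \emph{start tokens} and $d^-(p)$ \emph{end tokens}. Among them, $\min\{d^+(p),b^+(p)\}$ start tokens and $\min\{d^-(p),b^-(p)\}$ end tokens are \emph{good}, and the others are \emph{bad}. Checking the signs of $b(p)$ and $d(p)$ shows that
\[
\min\{d^+(p),b^+(p)\}-(d^-(p)-b^-(p))^+=b^+(p)-(b(p)-d(p))^+.
\]
So the number of good start tokens minus the number of bad end tokens equals the gain of $f$.

We view an edge with $f(p,q)>0$ as $f(p,q)$ unit walks from $p$ to $q$. A start token at $p$ is a walk from that token to $p$, and an end token is a walk from $p$ to that token. At every position, as many walks arrive as leave. Walks of the same type form a \emph{bundle}, for which we store only the multiplicity. A bundle from a position to a different position is a \emph{chord}. A bundle between a position and tokens of one kind (start or end, good or bad) is a \emph{stub}.

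\emph{Upward.} Each piece $P$ reports chords and stubs on $T_P$ such that no two chords cross. Noncrossing chords form an outerplanar graph, so there are $O(D)$ bundles. A leaf reports its tokens and its upper edge. The leader of an inner piece takes the union of the children's reports and follows Lemma~\ref{lem:assembly}. Initially, no chords cross, as the partition is noncrossing. Adding an edge adds its walks to a chord between consecutive positions, which crosses nothing.

When a position $t$ is deleted, all its edges have been added, so as many walks arrive at $t$ as leave it. We remove them by \emph{splices}. A splice takes an arriving and a leaving bundle at $t$ and concatenates as many pairs of walks as possible. Closed walks and \emph{complete} walks, which lead from a token to a token, are set aside. All other new walks join the bundle of their type. A splice exhausts a bundle at $t$, enlarges none at $t$, and preserves the balance at every position.

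As long as $t$ has both an arriving and a leaving chord, sort the chords at $t$ by their other endpoints, in the cyclic order that starts after $t$. Splice two neighbors in this order that have opposite directions. Let $a$ and $a'$ be their other endpoints. A chord crossing $\{a,a'\}$ has one endpoint strictly between $a$ and $a'$ in this order, and one strictly outside. The latter is not $t$, since we chose neighbors. So this chord would cross $\{a,t\}$ or $\{a',t\}$, which is impossible. Once all chords at $t$ have the same direction, we splice arbitrarily. Each such splice involves a stub and creates no chord.

After the root is done, every token lies on a complete walk. Hence the number $K$ of complete walks with two good tokens is at least the gain of $f$.

\emph{Downward.} We declare exactly these $K$ walks as \emph{kept}, and no closed walk. The leaders then undo their operations in reverse order, storing for every bundle how many of its walks are kept. Each parent tells its children these numbers for the bundles they reported. Suppose an operation added $j$ walks to a bundle, or to the walks set aside, of which $h$ are kept. We remove the $j$ walks and count $\min\{j,h\}$ of them as kept. For a splice, we return $j$ walks, $\min\{j,h\}$ of them kept, to each of the two spliced bundles. For an added edge, we assign the flow $\min\{j,h\}$ to that edge.

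Each of these steps preserves four invariants. No bundle or edge has more kept walks than walks. At every position, as many kept walks arrive as leave. No kept walk has a bad token. Exactly $K$ kept walks begin at a start token.

In the end, the kept walks on the edges form a pseudoflow $f'$ that lies between $0$ and $f$ on every edge. Its divergence at $p$ is the number of kept start tokens minus the number of kept end tokens. All of these are good, and no position has both kinds. So $f'$ is a flow of value $K$. Each level takes $O(D)$ rounds and polynomial local time.
\end{proof}

\subsection{Stage 3: Combine the Parts}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute $G'$ by Lemma~\ref{lem:layout}. Stage~1 gives a minimum cut and a pseudoflow of gain $\OPT$. Stage~2 gives a flow of value at least $\OPT$, which is therefore maximum. Both translate to $G$. The number of rounds is
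\[
\underbrace{O(\log n)}_{\text{iterations}}\cdot\underbrace{O(\log n)}_{\text{levels}}\cdot\underbrace{O(D\log^4n)}_{\text{words per report}}+\underbrace{O(D\log n)}_{\text{layout and trimming}}=O(D\log^6n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For the first item, give the sources supply $nW$ and the sinks supply $-nW$. This exceeds the total capacity entering or leaving any node. So the supplies do not restrict the flow, and every minimum cut contains all sources and no sink.

For the other items, a BFS tree yields the sides $V_1$ and $V_2$. All capacities from $V_2$ to $V_1$ are zero. With unit capacities from $V_1$ to $V_2$ and supplies $+1$ on $V_1$ and $-1$ on $V_2$, the integral flows are exactly the matchings. For node weights $w$, use the supplies $+w$ on $V_1$ and $-w$ on $V_2$, and capacities $nW+1$ from $V_1$ to $V_2$. A cut $X$ has value at most $nW$ if and only if $(V_1\setminus X)\cup(V_2\cap X)$ is a vertex cover, and then its value is the weight of this cover. The complement of an optimal cover is an optimal independent set.
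\end{proof}

\section{Outlook \& Open Problems}

We have not optimized the logarithmic factors, and three related problems remain out of reach of our proof.

The first is minimum-cost flow. With costs, a piece is described by a convex function of the flow through its terminals, and we do not know whether this function has a sketch of near-linear size. The second is maximum matching in non-bipartite planar networks, which our reduction to flows does not cover. The third concerns node capacities. If the incoming and outgoing edges of a node alternate, its capacity constraint is in general not circular, and Lemma~\ref{lem:circular} does not apply.

\appendix

\section{Fast Computation of the Layout}\label{app:layout}

In this section, we prove Lemma~\ref{lem:layout}. The deterministic algorithm of Ghaffari and Haeupler~\cite{GHa} takes $O(D\log n)$ rounds and gives each node the clockwise order of its edges in a planar drawing. We also compute a rooted BFS tree $\mathcal T$, whose depth is at most $D$.

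\subsection{Step 1: Create the Positions}

The positions are numbered in the order in which the following procedure creates them, starting at the root. The call $\textsc{Visit}(v)$ first creates a position of $v$. It then scans the edges of $v$, other than the parent edge, in clockwise order, beginning after the parent edge (or anywhere, at the root). For a non-tree edge, it creates a position of $v$ that is marked with this edge. For an edge to a child $w$, it calls $\textsc{Visit}(w)$ and then creates a position of $v$. There are $N=2|E|+1\le6n$ positions. A convergecast of counts and a downcast of offsets compute their numbers in $O(D)$ rounds.

The positions created during $\textsc{Visit}(w)$ form an interval, the \emph{block} of $w$. Consecutive positions have the same host or hosts that are adjacent in $\mathcal T$. Each tree edge corresponds to exactly two consecutive pairs, one at each end of a block.

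The graph $G'$ has three types of edges.
\begin{enumerate}
\item Each non-tree edge becomes an upper edge between its two marked positions, with the same capacities.
\item Each tree edge from $v$ to a child $w$ becomes a lower edge with the same capacities. It joins the first position of $w$ to the position just before it, which belongs to $v$.
\item Each position is joined to the next position of the same node by a lower edge of capacity $nW+1$ in both directions.
\end{enumerate}
The supply $b(v)$ is placed on the first position of $v$. The empty cut has value at most $nW$, so no minimum cut separates two positions of the same node. The cuts that do not separate such positions are exactly the cuts of $G$. A flow of $G'$ becomes a flow of $G$ of the same value if we ignore the edges of the third type. This proves Property~1.

Contracting $\mathcal T$ in the drawing turns the non-tree edges into loops at a single node. Their ends appear around this node in the order of the marked positions. As the loops do not intersect, the upper edges do not cross. A lower edge either joins consecutive positions or has exactly one block between its endpoints. A lower edge at a position of this block stays in the block or ends just before it. So the lower edges do not cross either. The degree bounds are immediate, which proves Property~2.

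Further, at most $D+1$ lower edges pass over the gap between $p$ and $p+1$. One of them may be $\{p,p+1\}$. Every other one spans the block of a non-root node that is an ancestor of, or equal to, the host of $p$ or of $p+1$. These two hosts are equal or adjacent in $\mathcal T$, so there are at most $D$ such nodes. A piece has at most two intervals, and every non-internal lower edge at one of its positions passes over an end of an interval. Hence it has at most $4(D+1)$ terminals, which will give Property~4.

\subsection{Step 2: Split the Pieces}

To split a piece $P$, halve each of its intervals. This gives at most four nonempty intervals $J_1<J_2<\cdots$. For $i<j$, the upper edges between $J_i$ and $J_j$ are nested. If there are any, let $\{a,a'\}$ be the outermost and $\{z,z'\}$ the innermost one, with $a\le z<z'\le a'$. We make the \emph{band} $[a,z]\cup[z',a']$ a child. The maximal intervals of each $J_i$ that avoid all bands are the other children.

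No upper edge leaves a band, as it would cross $\{a,a'\}$ or $\{z,z'\}$. In particular, all upper edges at the band of $(i,j)$ lie within $J_i\cup J_j$. If two bands intersected, one would contain an endpoint of an interval of the other. The upper edge at that endpoint joins a different pair of intervals, a contradiction. So the bands are disjoint.

Now consider an upper edge outside all bands. Both endpoints lie in the same $J_i$. No interval of a band lies between them, since the edge at its endpoint leaves $J_i$ and would cross this edge. So both endpoints belong to the same child. There are at most $6$ bands and $16$ other children. The maximum interval length is halved, rounding up, so all intervals are singletons at level $L$. This proves Property~3.

Finally, consider the tree edges that correspond to consecutive pairs within an interval. They form a subtree of $\mathcal T$ that spans the hosts of the interval and has diameter at most $2D$. For a piece with two intervals, we add one upper edge between them. This gives every piece a connected subgraph of $G$ of diameter at most $4D+1$. On each level, an edge of $G$ belongs to at most two of these subgraphs. The leader is the host of the first position of the piece. Pipelining on BFS trees of the subgraphs yields Property~5. Splitting a piece requires only $O(1)$ minima and maxima over its upper edges, followed by a broadcast. Thus, each level is built in $O(D)$ rounds. \qed

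\section{Proof of Theorem~\ref{thm:sketch}}\label{app:sketch}

We use the notation of Section~\ref{sec:sketch}. Appending dummy elements only adds constraints $d(t)=0$, so $H$ stays circular.

\subsection{Proof of the Size Bound}

There are $k/s$ non-clean squares of side $s$, namely those on the main diagonal. Each one that is split has two clean quarters. So the non-clean squares and the maximal clean squares have total side length $O(k\log k)$. This is the partition into Monge blocks of Fakcharoenphol and Rao~\cite{FR}.

Fix a maximal clean square $C$ of side $\sigma$ and a side length $s\le\sigma$. The squares of side $s$ that can arise in $C$ lie on fewer than $2\sigma/s$ diagonals parallel to the main diagonal. The \emph{scale} of a portal $R$ is the smallest $\Delta\in\{1,2,4,\dots\}$ with $\min_RA<\Delta$. There are $O(\log n)$ scales.

\begin{lemma}[Few Portals per Scale]
Each of these diagonals contains at most $4/\epsilon+2$ portals of scale $\Delta$.
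\end{lemma}
\begin{proof}
A portal of scale $\Delta$ has mass at least $\epsilon\Delta/2$. For $\Delta\ge2$, this holds because $\min_RA\ge\Delta/2$. For $\Delta=1$, it holds because the mass is a positive integer. Let $R_1,\dots,R_h$ be the portals in their order along the diagonal, with $h\ge3$. Pick a point of $R_1$ and a point of $R_h$ at which $A<\Delta$. The rectangle that they span lies in $C$, so it is clean, and it contains all cells of $R_2,\dots,R_{h-1}$. By \eqref{eq:mass} and \eqref{eq:rect}, we get $(h-2)\epsilon\Delta/2<2\Delta$.
\end{proof}

Hence the portals of side $s$ in $C$ have total side length $O(\epsilon^{-1}\sigma\log n)$. Summing over $s$ and $C$, all split squares have total side length $O(\epsilon^{-1}k\log^2k\log n)$. Every final square is a quarter of a split square, so this also bounds the number of words in the sketch.

\subsection{Proof of the Approximation and Submodularity}

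A final square that is not clean has side $1$, so all its points lie on its boundary. Consider a clean final square $R=[i_0,i_1]\times[j_0,j_1]$. Let $\alpha(i,j)$ and $\alpha'(i,j)$ be the two terms in \eqref{eq:fill}. By \eqref{eq:rect},
\[
A(i,j)-\alpha(i,j)=\mu([i_0,i]\times[j_0,j]),\qquad
A(i,j)-\alpha'(i,j)=\mu([i,i_1]\times[j,j_1]).
\]
Both masses are nonnegative, and on the boundary of $R$ one of them is zero. So $\tA\le A$, and \eqref{eq:fill} agrees with $\tA=A$ on the boundary. If $R$ has an interior point, it is not a portal, and $A(i,j)-\tA(i,j)\le\mu(R)\le\epsilon A(i,j)$. Altogether, $\tA$ is integral and
\begin{equation}\label{eq:approx}
(1-\epsilon)A\le\tA\le A.
\end{equation}

Next, we show that the masses $\widetilde\mu$ of $\tA$ are nonnegative in $R$. Let $x(i)=\mu([i_0,i]\times[j_0,j_1])$ and $z(j)=\mu([i_0,i_1]\times[j_0,j])$. Both are nondecreasing, and the two identities above give $\alpha'-\alpha=x(i)+z(j)-\mu(R)$. Therefore,
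\[
\tA(i,j)=\alpha(i,j)+\bigl(x(i)+z(j)-\mu(R)\bigr)^+.
\]
The function $\alpha$ is the sum of a function of $i$ and a function of $j$, so it contributes no mass. The second term is a convex function of $x(i)+z(j)$. Its increment from $i-1$ to $i$ is thus nondecreasing in $j$, which means that its masses are nonnegative. Every cell $(p,q)$ with $p\ne q$ lies in a clean final square, so $\widetilde\mu(p,q)\ge0$ for all of them.

We have $\tA=A$ on the main diagonal and on the outer boundary of the table, as these points are interior to no final square. Only there can $S(i,j)$ be empty, be equal to $T$, or coincide with another $S(i',j')$. Hence $g(S(i,j))=\tA(i,j)$ defines a nonnegative integer function on the arcs, with $g(\emptyset)=g(T)=0$. The identity in \eqref{eq:mass} holds with $\widetilde\mu$ and $g$ in place of $\mu$ and $H$.

Let $I$ and $J$ be crossing arcs. Then $I\cap J$ and $I\cup J$ are arcs. We may assume that $I\setminus J$, $I\cap J$, and $J\setminus I$ appear in this cyclic order. By telescoping,
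\[
g(I)+g(J)-g(I\cap J)-g(I\cup J)=\sum_{t_p\in I\setminus J}\ \sum_{t_q\in J\setminus I}\widetilde\mu(p,q)\ge0.
\]
By Lemma~\ref{lem:base}(e), the polyhedron $\{d:d(T)=0,\ d(I)\le g(I)\text{ for all arcs }I\}$ is $B(\tH)$ for a cut function $\tH$, which is circular by definition. By \eqref{eq:arcs} and \eqref{eq:approx},
\[
(1-\epsilon)B(H)\subseteq B(\tH)\subseteq B(H).
\]
Lemma~\ref{lem:base}(a) now gives $(1-\epsilon)H\le\tH\le H$ on all subsets. It also expresses $\tH(Y)$ as a linear program with $O(k^2)$ constraints. The dummy coordinates vanish on $B(H)$, hence on $B(\tH)$, and can be dropped. \qed

\end{document}
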